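\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\sO}{\mathcal O}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pr}{pr}

\title[Good complexifications and property (T)]{Good complexifications and property (T):\\ towards a question of Totaro}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14P25, 14F35, 22D55, 58E20}
\keywords{good complexification, fundamental group, property (T)}

\begin{document}

\begin{abstract}
Let $M$ be a closed manifold which is the real locus of a smooth affine variety and a deformation retract of its complex locus. A question of Totaro suggests that $\pi_1(M)$ is virtually abelian. We prove this modulo a normal subgroup with Kazhdan's property (T). This settles the problem, in every dimension, for amenable groups and more generally for groups with the Haagerup property.
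\end{abstract}

\maketitle

\section{Introduction}

A \emph{good complexification} of a closed connected manifold $M$ is a smooth affine variety $U$ over $\R$ such that $U(\R)$ is diffeomorphic to $M$ and the inclusion $U(\R)\subset U(\C)$ is a homotopy equivalence. Totaro \cite{Tot03}, continuing work of Kulkarni \cite{Kul78}, asked whether such a manifold carries a metric of nonnegative sectional curvature. In view of the Cheeger--Gromoll theorem \cite{CG72}, the group-theoretic part of his question is the following.

\begin{question}\label{question}
Let $M$ be a closed connected manifold with a good complexification. Is $\pi_1(M)$ virtually abelian?
\end{question}

The answer is positive in dimension at most three (\cite{Kul78}, \cite{Tot03}, \cite{BM15}). In arbitrary dimension the closest earlier result is the splitting theorem of Biswas, Mj and Parameswaran \cite{BMP16}: a subgroup of finite index in $\pi_1(M)$ is an extension of $\Z^k$ by a group with vanishing virtual first Betti number. This puts no restriction on groups whose virtual first Betti number is already zero. We prove

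\begin{theorem}\label{main}
Let $M$ be a closed connected manifold of dimension $n$ with a good complexification. Then $\pi_1(M)$ has a normal subgroup $N$ with property {\rm(T)} such that $\pi_1(M)/N$ is virtually abelian of rank at most $n$.
\end{theorem}

\begin{corollary}\label{cor}
Let $M$ be as above.
\begin{enumerate}
\item Every quotient of $\pi_1(M)$ with the Haagerup property is virtually abelian. In particular this holds for every amenable quotient.
\item If the virtual first Betti number of $M$ is zero, then $\pi_1(M)$ has property {\rm(T)}.
\end{enumerate}
\end{corollary}

No linearity or residual finiteness is assumed. For example, $\pi_1(M)$ cannot map onto a group of intermediate growth, onto an infinite simple amenable group, onto Thompson's group $T$ or $V$, or onto a Burger--Mozes group.

Theorem \ref{main} does not answer Question \ref{question} completely: we do not prove that $N$ is finite. The one case left open is that of a group with an infinite normal Kazhdan subgroup. The recent theorems on fundamental groups of special varieties (\cite{OAI26}, \cite{JL26}) do not decide it, since we do not know that a good complexification is special.

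We prove the theorem by induction on the dimension. For this purpose we replace the homotopy equivalence by a weaker condition, the injectivity of restriction to the real locus on cohomology with local coefficients. In Section 2 we show that this condition forces linear quotients to be virtually abelian. In Section 3 we show that it passes to a fibre of the invertible function attached to a surjection onto $\Z$. We do not use the splitting theorem of \cite{BMP16}.

The main task is then to find such a surjection, on a subgroup of finite index, when property (T) fails. On a compact K\"ahler manifold the failure of (T) gives an equivariant pluriharmonic map to a Hilbert space, by Mok \cite{Mok95} and Korevaar--Schoen \cite{KS97}. On an open variety one has to allow infinite energy, as Jost--Zuo \cite{JZ97} and Mochizuki \cite{Moc07} do for finite-dimensional targets. In Section 4 we construct a map to a Hilbert space with precise logarithmic growth. Here the real structure is essential, because sections which are odd under complex conjugation have a spectral gap.

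Let $q$ be the rank of this map. A Monge--Amp\`ere computation gives a $q$-dimensional torus near infinity on which the map has linearly independent periods. This torus can be replaced by a cycle in the real locus. Using that a real analytic curve has no end points, we show in Section 5 that the cycle has the same image as the whole real locus. The group therefore acts on a Euclidean space of dimension $q$, and we are back in the linear case.

\begin{center}
{\bf Notation}
\end{center}

We identify a real variety $U$ with its space of complex points. We write $\sigma$ for complex conjugation, and also for its lifts to coverings. We put $d^c=i(\bar\partial-\partial)$, so that $d^c\log|z|=d\arg z$. A map $A+ih$ is then holomorphic if and only if $dA=-d^ch$.

Let $\varrho$ be an orthogonal representation of a group on a real Hilbert space $H$. A \emph{cocycle} is a map $b$ with $b(\gamma\delta)=b(\gamma)+\varrho(\gamma)b(\delta)$. It defines the affine action $v\mapsto\varrho(\gamma)v+b(\gamma)$. We refer to \cite{BHV08} for property (T), and we use the following theorem of Shalom \cite{Sha00}: a finitely generated group without (T) has a cocycle which is not a pointwise limit of coboundaries.

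\section{Admissible coverings and the linear case}

We first formulate the statement on which the induction runs.

\begin{definition}\label{def}
Let $U$ be a smooth geometrically connected affine real variety whose real locus $M$ is compact and non-empty. Let $\tilde U\to U$ be a connected Galois covering with group $\Gamma$, and let $\tilde M$ be the preimage of $M$. The covering is \emph{admissible} if
\begin{enumerate}
\item $\sigma$ lifts to an involution of $\tilde U$ which commutes with $\Gamma$ and fixes $\tilde M$ pointwise;
\item the restriction $H^*(U,V)\to H^*(M,V)$ is injective for every $\Z\Gamma$-module $V$.
\end{enumerate}
\end{definition}

The universal covering of a good complexification is admissible. Indeed $\tilde M$ is connected, so the lift of $\sigma$ fixing one of its points fixes all of them. The conjugates of this lift under $\Gamma$ have the same property, and so they coincide with it. Thus Theorem \ref{main} is a special case of

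\begin{theorem}\label{general}
Let $\tilde U\to U$ be an admissible covering with group $\Gamma$, and let $n=\dim U$. Then $\Gamma$ has a normal subgroup $N$ with property {\rm(T)} such that $\Gamma/N$ is virtually abelian of rank at most $n$.
\end{theorem}

From now on we fix an admissible covering. We also fix a real closed embedding $U\subset\mathbb A^m$ and a smooth projective real compactification $X$ of $U$ which dominates the closure of $U$ in $\mathbb P^m$. We assume that $D=X\setminus U$ has simple normal crossings, and denote its irreducible components over $\C$ by $D_i$.

\begin{lemma}\label{basic}
The manifold $\tilde M$ is connected. If $\Gamma'\subset\Gamma$ has finite index, then $\tilde U\to U'=\tilde U/\Gamma'$ is admissible, and a smooth projective model $X'$ of $U'$ satisfies $H^j(X',\sO_{X'})=0$ for $j>0$.
\end{lemma}

\begin{proof}
The Smith inequality says that $\dim H^*(M,\F_2)\le\dim H^*(U,\F_2)$. So the injection $H^*(U,\F_2)\to H^*(M,\F_2)$ is bijective, and $M$ is connected. Let $\Gamma_0\subset\Gamma$ be the image of $\pi_1(M)$ and consider
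\[
0\to V\to\Z[\Gamma/\Gamma_0]\to\Z\to0 .
\]
The image of $1$ in $H^1(U,V)$ vanishes on $M$, hence it vanishes. Thus $\Z[\Gamma/\Gamma_0]$ has an invariant element of degree one. This means that $\Gamma_0=\Gamma$, so $\tilde M$ is connected.

The finite covering $U'$ is a real affine variety whose real locus $M'$ is the preimage of $M$. Condition (2) for $U'$ follows from Shapiro's lemma. We may choose $X'$ to be a real compactification of $U'$. Let $\alpha$ be a holomorphic $j$-form on $X'$ with $j>0$. The form $\alpha-\sigma^*\alpha$ vanishes on $M'$, so its class vanishes on $U'$. By \cite{Del71}, the kernel of $H^j(X',\C)\to H^j(U',\C)$ is a sub-Hodge structure without $(j,0)$-part. Since $\sigma^*\alpha$ has type $(0,j)$, we get $\alpha=0$.
\end{proof}

We need a fixed point theorem of Haution \cite{Hau19}: a finite $p$-group acting on a complex projective variety $Y$ has a fixed point if $\dim Y<p-1$ and $\chi(Y,\sO_Y)$ is prime to $p$. It is applied in a similar way to rationally connected varieties in \cite{Xu20}.

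\begin{proposition}\label{linear}
The image of every homomorphism $\Gamma\to GL_d(\C)$ is virtually abelian.
\end{proposition}

\begin{proof}
The image is a finitely generated linear group. So for all but finitely many primes $p$ it has a subgroup $Q$ of finite index which is residually a finite $p$-group \cite[Ch.~4]{Weh73}. Take such a prime $p>n+1$. It is enough to show that every finite $p$-group quotient $P$ of $Q$ is abelian.

Write $P=\Gamma'/\Gamma''$ with $\Gamma''\subset\Gamma'$ of finite index in $\Gamma$. Let $Y$ be the normalisation of $X$ in $\tilde U/\Gamma''$. It has quotient singularities, so $\chi(Y,\sO_Y)=1$ by Lemma \ref{basic}. Hence $P$ fixes a point of $Y$. It then acts faithfully by deck transformations on a connected covering of $B\setminus D$, where $B\subset X$ is a small polydisc. As $\pi_1(B\setminus D)$ is abelian, so is $P$.
\end{proof}

\section{Passing to a fibre}

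The next statement lowers the dimension.

\begin{proposition}\label{fibre}
Let $\chi:\Gamma\to\Z$ be a surjection with kernel $N$. Then $N$ is the group of an admissible covering of a variety of dimension $n-1$.
\end{proposition}

\begin{proof}
Since $H^1(X,\sO_X)=0$, we have $H^1(U,\Z)=\sO(U)^*/\C^*$. Let $f:U\to\C^*$ represent $\chi$. As $\sigma^*\chi=\chi$, the unit $f\cdot\overline{f\circ\sigma}$ is constant, and it is positive on $M$. After scaling we have $f\circ\sigma=1/\bar f$. Thus $f$ maps $M$ to the unit circle. This map is surjective, because $\pi_1(M)$ maps onto $\Z$.

{\em Step 1. The fundamental group of a component of a general fibre maps onto $N$.}
Factor $f$ through a surjection $g:U\to C$ onto a smooth real curve, with connected general fibre. By \cite{Ver76}, $g$ is a fibre bundle over the complement $C^\circ$ of a finite $\sigma$-stable set. The image $N_0\subset N$ of the fundamental group of a fibre over $C^\circ$ is normal in $\Gamma$. Put $Q=\Gamma/N_0$.

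The components of the fibres of $\tilde U/N_0$ over $C^\circ$ form a connected Galois covering of $C^\circ$ with group $Q$. Every point of $C$ is the image of the centre of a disc in $U$ on which $g$ is not constant, so the local monodromies at the points of $C$ are finite. The covering therefore extends to a branched covering $\tilde C\to C$, and $g$ lifts to an equivariant map $\tilde U/N_0\to\tilde C$.

The involution $\sigma$ induces an antiholomorphic involution of $\tilde C$ which commutes with $Q$. Let $\ell$ be the component of its fixed locus which contains the image of the connected manifold $\tilde M$. The group $Q$ preserves the one-dimensional manifold $\ell$ and acts properly discontinuously on it. The action is faithful by the identity theorem. Since $Q$ is infinite, it is infinite cyclic or infinite dihedral. Since it maps onto $\Z$, we get $Q\simeq\Z$ and $N_0=N$.

{\em Step 2. Injectivity of restriction.}
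The map $f$ is a smooth fibre bundle outside a finite set of values. Multiplying $f$ by a general number of modulus one, we may assume that the ray $\R_{>0}$ avoids this set, that $1$ is a regular value of $f|_M$, and that $f^{-1}(1)$ lies over $C^\circ$. The real hypersurface $S=f^{-1}(\R_{>0})$ is transverse to $M$ and is diffeomorphic to $f^{-1}(1)\times\R$.

On $W=\tilde U/N$ choose a branch $a$ of $(\arg f)/2\pi$. For $k\in\Z$ put
\[
S_k=\{a=k\},\qquad W_k=\{k\le a\le k+1\}.
\]
Let $V$ be a $\Z N$-module and $\mathcal V=\Z\Gamma\otimes_{\Z N}V$. Cutting $U$ along $S$ gives an exact sequence
\[
\bigoplus_kH^j(W_k,V)\longrightarrow\bigoplus_kH^j(S_k,V)\stackrel{\delta}{\longrightarrow}H^{j+1}(U,\mathcal V).
\]
The sums are direct because the pieces have the homotopy type of finite complexes. The first map sends $(\gamma_k)$ to $(\gamma_k|_{S_k}-\gamma_{k-1}|_{S_k})$.

We claim that $\delta$ is injective on $H^j(S_0,V)$. Suppose that a class $\beta$ in this summand is the image of $(\gamma_k)$. Transporting a fibre of $f$ across $W_k$, along a path which avoids the exceptional values, shows that
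\[
\gamma_k|_{S_k}=0\iff\gamma_k|_{S_{k+1}}=0 .
\]
Moreover $\gamma_k|_{S_k}=\gamma_{k-1}|_{S_k}$ for $k\ne0$, and $\gamma_k=0$ for $|k|$ large. Induction from both ends gives $\gamma_0|_{S_0}=\gamma_{-1}|_{S_0}=0$. Hence $\beta=0$.

Now identify $S_0$ with $S$ and suppose that $\beta$ vanishes on $S\cap M$. By naturality of the sequence, $\delta\beta$ vanishes on $M$. By admissibility $\delta\beta=0$, and so $\beta=0$.

Let $F$ be a component of $f^{-1}(1)$ which meets $M$. It is a smooth affine real variety with real locus $F\cap M$. By Step 1, the preimage in $\tilde U$ of $F\subset S_0$ is a connected covering with group $N$. It inherits condition (1) of Definition \ref{def}, and we have just proved condition (2).
\end{proof}

\section{Holomorphic maps to Hilbert space}

In this section we turn the failure of property (T) into a holomorphic map. We assume $n\ge1$ and begin by fixing the geometry at infinity.

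A \emph{chart} is a coordinate polydisc $\{|z_j|<1/2\}$ in $X$, relatively compact in a larger one, in which $D=\{z_1\cdots z_l=0\}$. For $i\le l$ we put $t_i=-\log|z_i|$ and $\theta_i=\arg z_i$. Choose hermitian metrics on the bundles $\sO_X(D_i)$, compatibly with $\sigma$, such that the canonical sections $s_i$ satisfy $\tau_i:=-\log|s_i|\ge1$. Put $\tau=\sum\tau_i$.

We give $U$ a K\"ahler metric $\omega$ of Poincar\'e type for which $\sigma$ is an isometry. It is obtained by adding $-\sum dd^c\log\tau_i$ to a large K\"ahler form on $X$. In each chart it is comparable with
\[
\sum_{i\le l}\frac{dt_i^2+d\theta_i^2}{t_i^2}+\sum_{j>l}|dz_j|^2 .
\]
So it is complete of finite volume, and for $R\ge1$ we have
\begin{equation}\label{volume}
|d\tau|\le C\tau,\qquad \operatorname{vol}\{\tau\ge R\}\le C/R,\qquad\int_{\tau\le R}\tau^2\,\omega^n\le CR .
\end{equation}

Let $\hat U$ be the universal covering of $U$. Fix a point $x_0\in\hat U$ over $M$, and lift $\sigma$ so that it fixes $x_0$. We also write $x_0$ for the images of this point in $\tilde U$ and $U$. A \emph{section} for an orthogonal representation $(\varrho,H)$ of $\pi_1(U)$ is a $\varrho$-equivariant map $\hat U\to H$. If $\varrho\circ\sigma_*=\varrho$, for instance if $\varrho$ factors through $\Gamma$, then $\sigma$ acts on sections, and we may speak of \emph{even} and \emph{odd} sections.

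We write $\|\cdot\|$ for the $L^2$-norm on $U$ and $\|\cdot\|_K$ for the $L^2$-norm on a subset $K$. The Laplacian on sections is $\Delta=-\tr_\omega dd^c\ge0$. By completeness it is essentially self-adjoint on smooth sections with compact support. Local elliptic estimates hold with constants independent of $H$, as one sees by summing over an orthonormal basis.

Let $b$ be a cocycle of $\pi_1(U)$. A component in $\hat U$ of the preimage of a chart is stabilised by commuting meridians $\mu_1,\dots,\mu_l$. The \emph{residues} of $b$ are
\[
r_i=\frac1{2\pi}\lim_{k\to\infty}\frac{b(\mu_i^k)}k .
\]
By the mean ergodic theorem, $2\pi r_i$ is the projection of $b(\mu_i)$ to the space of $\mu_i$-invariant vectors. The cocycle identity shows that $r_i$ is fixed by every element commuting with $\mu_i$. Hence the residues along $D_i$ form a flat section, again denoted by $r_i$, on $T_i\setminus D$ for some neighbourhood $T_i$ of $D_i$ in $X$.

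Our goal is the following.

\begin{proposition}\label{map}
Suppose that $\Gamma$ does not have property {\rm(T)}. Then there are an orthogonal representation $(\varrho,H)$ of $\Gamma$, a cocycle with residues $r_i$, and a non-constant holomorphic map $\Phi=A+ih:\tilde U\to H\otimes\C$ such that
\begin{enumerate}
\item $A$ is equivariant for the affine action, and $h$ for the linear action;
\item $\Phi\circ\sigma=\bar\Phi$;
\item $h-\sum t_ir_i$ and the $\omega$-norm of its differential are bounded, locally on $X$.
\end{enumerate}
\end{proposition}

\subsection{Odd sections with prescribed residues}

Two lemmas prepare the construction of $h$.

\begin{lemma}\label{gap}
For every orthogonal representation of $\Gamma$, the operator $\Delta$ is invertible on odd $L^2$-sections.
\end{lemma}

\begin{proof}
The function $-\log\tau$ has bounded gradient. Outside a connected compact domain $K$ we have $\tr_\omega dd^c(-\log\tau)\ge c>0$. Multiplying by $|g|^2$ and integrating by parts, we get
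\[
\|g\|\le C(\|dg\|+\|g\|_K)
\]
for every section $g$ with compact support. Enlarging $K$, we may assume that it contains a small $\sigma$-stable ball $B$ around $x_0$. The Poincar\'e inequality for the function $|g|$ gives $\|g\|_K\le C(\|dg\|+\|g\|_B)$. If $g$ is odd, its mean on $B$ is zero, so $\|g\|_B\le C\|dg\|$. Altogether $\|g\|\le C\|dg\|$.
\end{proof}

\begin{lemma}\label{HR}
Let $\xi$ be a smooth closed real $L^2$-form of type $(1,1)$ with values in an orthogonal flat bundle. If $n\ge2$, assume that $\int\langle\xi\wedge\xi\rangle\wedge\omega^{n-2}=0$. Then
\[
\|\xi+dd^cg\|=\|\tr_\omega\xi-\Delta g\|
\]
for all $g$ in the domain of $\Delta$. In particular $\|dd^cg\|=\|\Delta g\|$.
\end{lemma}

\begin{proof}
This is clear for $n=1$. For $n\ge2$, a real $(1,1)$-form $\zeta$ satisfies
\[
\langle\zeta\wedge\zeta\rangle\wedge\frac{\omega^{n-2}}{(n-2)!}=\bigl(|\tr_\omega\zeta|^2-|\zeta|^2\bigr)\frac{\omega^n}{n!}.
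\]
If $g$ has compact support, apply this to $\zeta=\xi+dd^cg$ and use Stokes' theorem. The general case follows by approximation in the graph norm, first for $\xi=0$ and then for any $\xi$.
\end{proof}

\begin{lemma}\label{odd}
Let $b$ be a cocycle of $\Gamma$ with residues $r_i$. There is an odd pluriharmonic section $h_b$ which satisfies condition {\rm(3)} of Proposition \ref{map}. The period cocycle of the closed form $-d^ch_b$ has the residues $r_i$.
\end{lemma}

\begin{proof}
Choose cut-off functions $\chi_i$ on $X$, compatibly with $\sigma$, supported in $T_i$ and equal to $1$ near $D_i$. Put
\[
h_0=\sum\chi_i\tau_ir_i,\qquad\xi=dd^ch_0=\sum\xi_ir_i .
\]
Here $\xi_i=dd^c(\chi_i\tau_i)$ extends from $U$ to a smooth closed form on $X$ with support in $T_i$. The involution $\sigma$ commutes with $\Gamma$ and reverses the orientation of meridians. Therefore $h_0$ is odd.

We check the hypothesis of Lemma \ref{HR}. The scalar form $\langle r_i,\xi\rangle$ extends to a smooth closed form on $T_i$. By the Poincar\'e--Lelong formula, its class is that of the real divisor
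\[
2\pi\sum_j\langle r_i,r_j\rangle\,D_j\cap T_i ,
\]
whose coefficients are locally constant. If $A$ is any smooth $b$-equivariant map, this is the divisor of periods of the closed scalar form $\langle r_i,dA\rangle$ on $T_i\setminus D$. Its class in $H^2(T_i,\R)$ is therefore zero, by the exact sequence of the pair $(T_i,T_i\setminus D)$. It follows that
\[
\langle\xi\wedge\xi\rangle=\sum\xi_i\wedge\langle r_i,\xi\rangle
\]
is the differential of a smooth form on $X$. Smooth forms on $X$ are bounded for $\omega$, and $\omega$ is complete of finite volume. So Stokes' theorem applies and gives the hypothesis.

By Lemma \ref{gap} there is an odd $L^2$-section $g_0$ with $\Delta g_0=\tr_\omega\xi$. By Lemma \ref{HR}, $h_b=h_0+g_0$ is pluriharmonic.

In a chart, $g=h_b-\sum t_ir_i$ is a pluriharmonic $L^2$-section. Use the coordinates $-\log z_i$ for $i\le l$, and apply the mean value inequality to $|g|^2$ on polydiscs whose first $l$ radii are comparable with the $t_i$. This gives
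\[
|g|^2\le C\,t_1\cdots t_l
\]
on a smaller polydisc. So the plurisubharmonic function $|g|$ is $o(t_i)$ along each punctured coordinate disc. The maximum principle, applied to one variable after another, shows that $g$ is locally bounded on $X$. Gradient estimates on the same polydiscs then bound $|dg|_\omega$. In particular $\partial g/\partial t_i=O(1/t_i)$, so $d^cg$ has no residues. Since $-d^ct_i=d\theta_i$, the last assertion follows.
\end{proof}

\subsection{A limit argument}

Lemma \ref{odd} does not yet prove Proposition \ref{map}. The residues of $b$ may all vanish, and the periods of $d^ch_b$ need not factor through $\Gamma$. We deal with both points by studying cocycles without residues.

\begin{lemma}\label{slow}
Let $b'$ be a cocycle of $\pi_1(U)$ whose residues vanish. For every $\eta>0$ there is a smooth $b'$-equivariant map $A_\eta:\hat U\to H$ with $|dA_\eta|\le\eta\tau+C_\eta$.
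\end{lemma}

\begin{proof}
Consider the affine action of the meridians of a chart. Let $p$ be the average of the points $\mu^\nu\cdot0$ for $\nu\in\{0,\dots,k-1\}^l$. Then
\[
|\mu_ip-p|\le|b'(\mu_i^k)|/k ,
\]
which tends to zero as $k\to\infty$. Let $\kappa$ be a bump function on $\R^l$ whose translates by $2\pi\Z^l$ add up to $1$. The map
\[
\sum_{\nu\in\Z^l}\kappa(\theta-2\pi\nu)\,\mu^\nu p
\]
is equivariant and depends only on the angles $\theta_i$. Its derivatives in these variables are as small as we like if $k$ is large.

Glue finitely many such maps by a smooth partition of unity on $X$. They extend continuously to the real oriented blow-up of $X$ along $D$, which is compact. So their differences are bounded on the overlaps of the supports, and the derivatives of the partition of unity contribute a bounded term. Since $|d\theta_i|\le C\tau$, the estimate follows.
\end{proof}

\begin{lemma}\label{estimates}
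There is a compact set $K\subset U$ such that the following holds for every orthogonal representation of $\pi_1(U)$ and every smooth section $f$ in the domain of $\Delta$. The constants do not depend on the representation.
\begin{enumerate}
\item For each compact $K'\subset U$ we have $\|df\|_{K'}\le C_{K'}(\|df\|_K+\|\Delta f\|)$.
\item In a chart with $l=1$, put $w=-\log z_1$. Let $e(t)$ be the $L^2$-norm of $\partial f/\partial w$ on $\{t_1=t\}$, for Lebesgue measure in $(\theta_1,z_2,\dots,z_n)$. Then $e(t)\le e(1)+C\|\Delta f\|$ for $t\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $df\in L^2$, and $\|dd^cf\|=\|\Delta f\|$ by Lemma \ref{HR}.

(1) In a chart write the complexified monodromies as $\exp(-2\pi iB_j)$, with commuting self-adjoint operators $0\le B_j\le1$. The function
\[
v=z_1^{1+B_1}\cdots z_l^{1+B_l}\,\partial f/\partial z_k
\]
is single-valued and square-integrable for Lebesgue measure. Off $D$, its $\bar\partial$ has Euclidean $L^2$-norm at most $C\|\Delta f\|$. As $v$ is square-integrable, this is also its distributional $\bar\partial$ on the whole chart. In one variable the Cauchy--Pompeiu formula gives
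\[
\|v\|_{\{|z|<1/2\}}\le C\bigl(\|v\|_{\{1/4<|z|<1/2\}}+\|\bar\partial v\|_{\{|z|<1/2\}}\bigr)
\]
for the Euclidean norms. Apply this in each variable in turn. We can take for $K$ the union of the resulting closed products of annuli, for a finite cover of $X$ by charts.

(2) Regard $F=\partial f/\partial w$ as a function of $t=t_1$ with values in the Hilbert space of $L^2$-sections on a slice. The operator $B=-i\partial/\partial\theta_1$ is self-adjoint on this space. Put $G=(\partial_t+B)F=2\,\partial F/\partial\bar w$. The local form of $\omega$ gives
\[
\int_1^\infty|F(t)|^2\,dt<\infty,\qquad\int_1^\infty t^2|G(t)|^2\,dt\le C\|\Delta f\|^2 .
\]
Hence $\int_1^\infty|G|\,dt\le C\|\Delta f\|$. Split $F=F_++F_-$ according to the spectral subspaces $B\ge0$ and $B<0$. Then
\[
\partial_t|F_+|\le|G|,\qquad\partial_t|F_-|\ge-|G| .
\]
Integrate the first inequality from $1$ to $t$. Integrate the second from $t$ to infinity, along a sequence on which $F$ tends to zero.
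\end{proof}

\begin{proof}[Proof of Proposition \ref{map}]
By Shalom's theorem there is a cocycle $b$ for a representation $(\varrho,H)$ of $\Gamma$ which is not a pointwise limit of coboundaries. We may assume that $H$ is separable. Let $A_b:\hat U\to H$ be the primitive of $-d^ch_b$ which vanishes at $x_0$. It is even and pluriharmonic. By Lemma \ref{odd}, the cocycle
\[
b'(\gamma)=b(\gamma)-A_b(\gamma x_0)
\]
of $\pi_1(U)$ has no residues. It satisfies $b'\circ\sigma_*=b'$. After averaging under $\sigma$, we may therefore take the maps $A_\eta$ of Lemma \ref{slow} to be even.

{\em Step 1. Almost harmonic sections.}
We use the Gaussian construction \cite[A.7]{BHV08}. It realises $H$ as a space of centred real Gaussian variables on a probability space $\Omega$, and $\varrho$ as the restriction of a measure-preserving action of $\Gamma$. We keep the letter $\varrho$ for the action on $\mathcal G=L^2(\Omega,\C)$, which we regard as a real Hilbert space. For $\varepsilon>0$ the formula
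\[
\varrho_\varepsilon(\gamma)=e^{i\varepsilon b'(\gamma)}\varrho(\gamma)
\]
defines an orthogonal representation of $\pi_1(U)$. Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Then
\[
F=\chi(\eta\varepsilon\tau)\,e^{i\varepsilon A_\eta}
\]
is an even section for $\varrho_\varepsilon$. By \eqref{volume} with $R=1/(\eta\varepsilon)$,
\[
\|dF\|^2\le C(\eta\varepsilon+\varepsilon^2C_\eta^2).
\]
Take $\eta=1/j$, and then take $\varepsilon=\varepsilon_j\to0$ small enough. We obtain even sections $F_j$ with $\|dF_j\|^2\le C\varepsilon_j/j$. They converge in $\mathcal G$ to the constant $1$, uniformly on compact subsets of $\hat U$.

Put $s_j=\sqrt j/\varepsilon_j$ and $f_j=e^{-s_j\Delta}F_j$. The spectral theorem gives
\begin{equation}\label{heat}
\|f_j-F_j\|^2\le s_j\|dF_j\|^2\to0,\qquad\|\Delta^kf_j\|\le C_ks_j^{-k}=o(\varepsilon_j)\quad(k\ge1).
\end{equation}
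By elliptic estimates, $f_j\to1$ locally uniformly on $\hat U$. The section $f_j$ is the integral of $F_j$ against the heat kernel of $\hat U$. So it is even, and each value $f_j(x)$ is a function on $\Omega$ bounded by $1$. Hence, for fixed $\gamma\in\pi_1(U)$ and $x\in\hat U$,
\begin{equation}\label{almost}
f_j(\gamma x)-\varrho(\gamma)f_j(x)=\bigl(e^{i\varepsilon_jb'(\gamma)}-1\bigr)\varrho(\gamma)f_j(x)=i\varepsilon_jb'(\gamma)+o(\varepsilon_j)
\end{equation}
in $\mathcal G$.

{\em Step 2. The limit.}
With $K$ as in Lemma \ref{estimates}, put
\[
m_j=\max(\varepsilon_j,\|df_j\|_K),\qquad G_j=\frac{f_j-f_j(x_0)}{m_j}.
\]
By \eqref{heat}, Lemma \ref{estimates}(1) and elliptic estimates, the maps $G_j$ and all their derivatives are bounded on compact subsets of $\hat U$. By Lemma \ref{HR} we have $\|dd^cG_j\|\to0$. Taking the limit along a free ultrafilter, we get an even pluriharmonic map $G$ from $\hat U$ to the ultrapower $\mathcal G'$ of $\mathcal G$. Let $c=\lim\varepsilon_j/m_j\in[0,1]$ and
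\[
A=G+icA_b:\hat U\to\mathcal G' .
\]
By \eqref{almost}, $A$ is equivariant for the linear action $\varrho$ on $\mathcal G'$ and the cocycle
\[
b''(\gamma)=icb(\gamma)+\left[\frac{\varrho(\gamma)f_j(x_0)-f_j(x_0)}{m_j}\right]_j .
\]
Both factor through $\Gamma$. So $A$ is an even pluriharmonic map on $\tilde U$.

The map $A$ is not constant. If $c=0$, this holds because $\|dA\|_K=1$. If $c>0$ and $A$ were constant, then $b''=0$. Projecting from $\mathcal G$ to the invariant subspace $iH$, we would find that $b$ is a pointwise limit of coboundaries.

{\em Step 3. The conjugate map.}
From now on $\mathcal G'$ is only regarded as a real Hilbert space. The closed form $d^cA$ is odd, so it restricts to zero on $M$. By admissibility $d^cA=dh$ for a section $h$, which we can take to be odd. The map $\Phi=A+ih$ to $\mathcal G'\otimes_\R\C$ is holomorphic and satisfies (1) and (2). To obtain (3), we show that the odd pluriharmonic section $u=h-h_{b''}$ vanishes.

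Take a chart with $l=1$, and apply Lemma \ref{estimates}(2) to $f_j/m_j$. In the limit, the holomorphic function $\partial G/\partial w$ has bounded $L^2$-norms on the slices. By the mean value inequality it is bounded on a smaller chart. By Lemma \ref{odd}, the $w$-derivatives of $A_b$ and $h_{b''}$ are bounded as well. Hence $\partial u/\partial w$ is bounded.

Fix $z_2,\dots,z_n$ and consider averages over long intervals of a vertical line in the $w$-plane. The averages of $\partial u/\partial\theta_1$ tend to zero, since $|u|$ is periodic. The averages of $\partial u/\partial t_1$ tend to zero, since $-d^ch=dA$ and $-d^ch_{b''}$ have the same residues. By equivariance, both limits are uniform in the position of the interval. The Poisson formula on a half-plane now gives $\partial u/\partial w\to0$ as $t_1\to\infty$. Thus $|u|=o(t_1)$.

By the maximum principle, the plurisubharmonic function $|u|$ is bounded near the smooth points of $D$. It extends across them, and then across the singular locus of $D$, which has codimension at least two. So it is constant on $X$. Since $u$ is odd, it vanishes at $x_0$. Hence $u=0$.
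\end{proof}

\section{Euclidean actions via a parity argument}

Let $\Phi=A+ih:\tilde U\to H\otimes\C$ be as in Proposition \ref{map}. We now write $b$ for its cocycle, and $q\ge1$ for the maximal rank of $d\Phi$. The section $h$ vanishes on the maximal totally real submanifold $\tilde M$. So $A|_{\tilde M}$ has rank at most $q$ everywhere, and rank $q$ at a general point.

\begin{lemma}\label{rank}
In some chart there are $q$ linearly independent residues.
\end{lemma}

\begin{proof}
Let $\psi=\log(1+|x|^2)$ on $U\subset\mathbb A^m$. It is a strictly plurisubharmonic exhaustion with $dd^c\psi\le C\omega$ and $\tau\le C(1+\psi)$. For $R\ge1$ the function
\[
u_R=\sqrt{R^2+|h|^2}
\]
is smooth and plurisubharmonic on $U$, and $u_R\le R+C(1+\psi)$. Put
\[
I(R)=\int_U(dd^cu_R)^q\wedge(dd^c\psi)^{n-q}.
\]

We recall the usual comparison of masses. If $v,v'$ are smooth plurisubharmonic exhaustions with $v\le v'+C$, then $\int(dd^cv)^n\le\int(dd^cv')^n$. To see this, apply Stokes' theorem to a regularised maximum of $v+k$ and $(1+\delta)v'$, and let $k\to\infty$ and $\delta\to0$. For $s>0$, the functions $u_1+s\psi$ and $u_R+s\psi$ therefore have the same finite mass. Comparing the coefficients of $s^{n-q}$ gives $I(R)=I(1)$.

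The semipositive form $\beta=dd^c|h|^2$ has the same rank as $d\Phi$. We have $dd^cu_R\le\beta/(2u_R)$, with equality at the points of $M$. In particular $I(1)>0$. Assuming that the lemma is false, we show that
\begin{equation}\label{finite}
\int_Uu_1^{-q}\,\beta^q\wedge\omega^{n-q}<\infty .
\end{equation}
Dominated convergence then gives $I(R)\to0$ as $R\to\infty$, a contradiction.

The statement \eqref{finite} is local on $X$. Put $L=\sum t_ir_i$. By Proposition \ref{map}(3),
\[
1+|L|\le Cu_1,\qquad\beta\le2\,dd^c|L|^2+C\omega .
\]
In the coordinates $-\log z_i$, the matrix of $dd^c|L|^2$ is a constant multiple of the Gram matrix of the $r_i$. Expand in principal minors, using the diagonal model for $\omega$. The integrand in \eqref{finite} is then bounded by a constant times
\[
\sum_J(1+|L|)^{-q}\prod_{i\in J}t_i^2\;\omega^n ,
\]
where $J$ runs over the sets for which $(r_i)_{i\in J}$ is linearly independent. By assumption $|J|<q$. Hence the Lebesgue integral of $(1+|L|)^{-q}$ in the variables $(t_i)_{i\in J}$ is bounded, uniformly in the other variables. The measure in the other variables is finite. This proves \eqref{finite}.
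\end{proof}

Let $\mu_1,\dots,\mu_q\in\Gamma$ be commuting meridians with independent residues $r_1,\dots,r_q$. Let $\Lambda$ be the group they generate and $E\subset H$ the span of their residues. The group $\varrho(\Lambda)$ fixes $E$ pointwise, and $\pr_Eb(\mu_i)=2\pi r_i$. So $\pr_E\circ\,b$ identifies $\Lambda$ with a lattice in $E$, and $\pr_E\circ A$ induces a map
\[
a:\tilde U/\Lambda\longrightarrow E/\Lambda .
\]

\begin{lemma}\label{parity}
There is a compact set $K\subset H$ such that $A(\tilde M)=\Lambda\cdot K$ for the affine action.
\end{lemma}

\begin{proof}
{\em Step 1. A cycle in the real locus.}
The torus swept out by the angles $\theta_1,\dots,\theta_q$ lifts to $\tilde U/\Lambda$, and $a$ has degree $\pm1$ on it. So the generator of $H^q(E/\Lambda,\F_2)$ pulls back to a non-zero class on $\tilde U/\Lambda$. Apply admissibility to the module of all functions $\Gamma/\Lambda\to\F_2$. It shows that this class is still non-zero on $\tilde M/\Lambda$.

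By Thom \cite{Tho54}, every homology class modulo two is represented by a closed manifold. We obtain a closed $q$-manifold $Z$ and a map $Z\to\tilde M/\Lambda$ whose composition with $a$ has odd degree. By analytic approximation \cite{Gra58}, we may take both to be real analytic. Let $z:\tilde Z\to\tilde M$ be the induced map of $\Lambda$-coverings, and put $B=A\circ z$. Then $\pr_E\circ B:\tilde Z\to E$ is proper of odd degree. It is enough to prove that $A(\tilde M)\subset B(\tilde Z)$.

{\em Step 2. An open set with an odd number of preimages.}
Over a small ball around a regular value $e$, the map $\pr_E\circ B$ has an odd number of analytic inverse branches $y_1,\dots,y_d$. After moving $e$ and shrinking the ball, any two of the analytic maps $B\circ y_j$ are either identical or nowhere equal. One class $J$ of identical maps has odd cardinality, and we may assume that $1\in J$.

Put $x=z(y_1(e))$. Near $x$, the map $\pr_E\circ A:\tilde M\to E$ is a submersion with the local section $z\circ y_1$. Since $A|_{\tilde M}$ has rank at most $q=\dim E$, it is locally constant on the fibres of this submersion. Thus
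\[
A=B\circ y_1\circ\pr_E\circ A\quad\text{near }x .
\]
For $x'\in\tilde M$ near $x$, the solutions $y\in\tilde Z$ of $B(y)=A(x')$ are therefore exactly the points $y_j(\pr_EA(x'))$ with $j\in J$.

{\em Step 3. Continuation along a curve.}
Let $x''\in\tilde M$ be arbitrary. As $\tilde M$ is connected, there is an analytic map $c:\R\to\tilde M$ with $c(0)=x$ and $c(1)=x''$. For example, take a geodesic of an analytic metric lifted from $M$. Extend $c$ and $z$ to holomorphic maps into $\tilde U$, compatible with conjugation. They are defined on a neighbourhood $O$ of $\R$ in $\C$ and on a complexification $\tilde Z_\C$ of $\tilde Z$. The set
\[
\mathcal C=\{(s,y)\in O\times\tilde Z_\C\ :\ \Phi(c(s))=\Phi(z(y))\}
\]
is the common zero set of a family of holomorphic functions, so it is analytic. It is stable under conjugation. Its real locus is proper over $\R$, because $\pr_E\circ B$ is proper.

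By Step 2, $\mathcal C$ has exactly $|J|$ real points over $s=0$. Near each of them, the projection of the defining equation to $E\otimes\C$ cuts out a smooth curve which is \'etale over $O$. The set $\mathcal C$ is locally contained in this curve, and by Step 2 it contains the real arc of the curve. So the two coincide locally.

Now normalise the union of the one-dimensional irreducible components of $\mathcal C$. We get a Riemann surface, possibly disconnected, with an antiholomorphic involution. Its fixed locus $\mathcal N$ is a one-dimensional manifold without boundary. The projection $\mathcal N\to\R$ is proper, and $0$ is a regular value with $|J|$ preimages. So it has non-zero degree modulo two, and it is surjective. A point over $s=1$ gives $y\in\tilde Z$ with $B(y)=A(x'')$.
\end{proof}

\begin{proposition}\label{indicable}
If $\Gamma$ does not have property {\rm(T)}, then a subgroup of finite index in $\Gamma$ maps onto $\Z$.
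\end{proposition}

\begin{proof}
Keep the notation above. The component of $b|_\Lambda$ in $E^\perp$ is a cocycle, and its value at $\mu_i^k$ is $o(|k|)$. Hence its value at $\lambda\in\Lambda\simeq\Z^q$ is $o(|\lambda|)$. The component in $E$ has norm comparable with $|\lambda|$. By Lemma \ref{parity},
\[
\operatorname{dist}(v,E)=o(|v|)\qquad\text{for }v\in A(\tilde M),\ |v|\to\infty .
\]
For $\gamma\in\Gamma$, apply this to
\[
v=A(\gamma\mu_i^kx_0)=2\pi k\,\varrho(\gamma)r_i+o(k).
\]
We find that $\varrho(\gamma)r_i\in E$. So $E$ is invariant under $\varrho(\Gamma)$, and $\pr_E\circ\,b$ defines an action of $\Gamma$ on $E$ by affine isometries. The image of $\Gamma$ is a linear group containing a lattice of translations. It is infinite, and it is virtually abelian by Proposition \ref{linear}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
We argue by induction on $n$. If $\Gamma$ has property (T), which includes the case $n=0$, take $N=\Gamma$. Otherwise Proposition \ref{indicable} gives a subgroup $\Gamma_1$ of finite index and a surjection $\Gamma_1\to\Z$. By Lemma \ref{basic} and Proposition \ref{fibre}, its kernel $\Gamma_2$ is the group of an admissible covering in dimension $n-1$. So $\Gamma_2$ is finitely generated, and it has a normal subgroup $N_2$ with property (T) such that $\Gamma_2/N_2$ is virtually abelian of rank at most $n-1$.

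Choose a characteristic subgroup $\Gamma_3\subset\Gamma_2$ of finite index whose image in $\Gamma_2/N_2$ is free abelian. The group $N_3=N_2\cap\Gamma_3$ has property (T), hence finite abelianisation. It is therefore the kernel of $\Gamma_3\to H_1(\Gamma_3,\Q)$, and so it is normal in $\Gamma_1$. The quotient $\Gamma_1/N_3$ is virtually polycyclic of Hirsch length at most $n$. It is linear by the Auslander--Swan theorem \cite[Ch.~2]{Weh73}, hence virtually abelian by Proposition \ref{linear}.

Finally choose a subgroup $\Gamma_4\subset\Gamma_1$, normal of finite index in $\Gamma$, whose image in $\Gamma_1/N_3$ is free abelian. As before, $N=N_3\cap\Gamma_4$ has property (T) and is the kernel of $\Gamma_4\to H_1(\Gamma_4,\Q)$. So $N$ is normal in $\Gamma$, and $\Gamma/N$ is virtually abelian of rank at most $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In a group with the Haagerup property, every subgroup with property (T) is finite. So a quotient as in (1) is a finitely generated extension of a virtually abelian group by a finite normal subgroup. Such a group is virtually abelian. In case (2), the virtually abelian group $\pi_1(M)/N$ must be finite. Thus $N$ has finite index, and $\pi_1(M)$ has property (T).
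\end{proof}

\end{document}
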